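\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\arabic*)}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
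\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\hc}{h_{\mathrm{crit}}}
\DeclareMathOperator{\PC}{PC}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\title[Finiteness of post-critically finite endomorphisms]{All but finitely many post-critically finite endomorphisms of given degree preserve a web or a pluricanonical form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $N\geq2$ and $d\geq2$. We prove that only finitely many conjugacy classes of post-critically finite endomorphisms of $\PP^N$ of degree $d$ preserve neither a web nor, up to a constant, a rational pluricanonical form. The same holds for endomorphisms of sufficiently small critical height. The proof combines arithmetic equidistribution with two analytic results. The first says that the bifurcation measure is nonzero on every subvariety of the moduli space whose general member preserves no such structure. The second says that, in the absence of an invariant web, a critical hypersurface cannot bifurcate evenly along its whole extent.
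\end{abstract}
\keywords{Post-critically finite endomorphisms, moduli space, bifurcation measure, critical height, invariant webs}
\subjclass[2020]{Primary 37F80, 37P45; Secondary 32H50, 37P30}
\maketitle

\section{Introduction}\label{sec:intro}

Fix integers $N\geq2$ and $d\geq2$. Let $X:=\PP^N$, and let $\cM$ be the moduli space of endomorphisms of $X$ of algebraic degree $d$, up to projective conjugacy. An endomorphism $f$ with critical set $C(f)$ is \emph{post-critically finite} (PCF) when $\PC(f):=\bigcup_{n\geq1}f^n(C(f))$ is a hypersurface. We call $f$ \emph{special} if it preserves a web with at most $2^N$ branches, or if $f^*\Omega=c\,\Omega$ for a constant $c$ and a nonzero rational pluricanonical form $\Omega$. Here a web is a multivalued algebraic foliation, of any codimension strictly between $0$ and $N$ (Definition~\ref{def:web}).

On $\PP^1$, PCF maps are Zariski dense in the moduli space. In higher dimension, symmetric products and cones turn them into infinitely many PCF classes of each degree, and Latt\`es maps give others. Beyond such constructions only sporadic examples are known, among them those of Forn\ae ss and Sibony \cite{FS92} and of Koch \cite{Koc13}. The dynamics of a PCF endomorphism is now well constrained. Sun and Zhao \cite{SZ26} described its Fatou set, and Le \cite{Le26} showed that its nonzero multipliers are repelling and that PCF families are isospectral. It has remained unclear how many maps this theory is about. Ingram, Ramadas and Silverman \cite{IRS} conjectured that PCF classes are not Zariski dense in $\cM$, and Gauthier, Taflin and Vigny \cite{GTV} proved it, without identifying the proper subvariety which contains them. We show that the sporadic examples are finite in number.

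\begin{mainthm}
Let $N\geq2$ and $d\geq2$. Up to conjugacy, only finitely many post-critically finite endomorphisms of $\PP^N$ of degree $d$ are not special.
\end{mainthm}

Consequently, the non-special PCF maps of degree $d$ are rigid, have models over one number field, and have post-critical hypersurfaces of bounded degree (Corollary~\ref{cor:uniform}). Special maps are not Zariski dense (Proposition~\ref{prop:general}), so the sparsity theorem of \cite{GTV} follows as well. They cannot be dropped from the statement (Example~\ref{ex:infinite}), and non-special PCF maps exist (Example~\ref{ex:FS}).

\subsection*{The bifurcation measure}
Let $L(f)$ be $\log d$ plus the sum of the Lyapunov exponents of the equilibrium measure of $f$. This is a continuous plurisubharmonic (psh) function on $\cM$. An irreducible subvariety $Z\subset\cM$ is \emph{special} if a dense Zariski open subset of $Z$ consists of special classes.

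\begin{thmA}
Let $Z\subset\cM$ be an irreducible subvariety of dimension $m\geq1$ which is not special. Then the measure $(dd^cL)^m$ is nonzero on $\Reg Z$.
\end{thmA}

The case $Z=\cM$ is proved in \cite{GTV}, where the problem of describing the subvarieties with vanishing bifurcation measure is raised.

\subsection*{Balanced hypersurfaces}
Fix once and for all an integer $n_0$ with $(N+1)d^{N-n_0}\leq1/2$, and set
\[
\cP(f):=f(C(f))\cup\dots\cup f^{n_0}(C(f)).
\]
For a holomorphic family $(f_s)_{s\in S}$, let $\hT$ be the fibred Green current on $S\times X$ and $\pi$ the projection to $S$. A family $\cY\subset S\times X$ of hypersurfaces $Y_s$ has the bifurcation current $\Theta_\cY:=\pi_*(\hT^N\wedge[\cY])$.

\begin{thmB}
Let $(f_s)$ be a holomorphic family over the unit disc, no member of which preserves a web with at most $2^N$ branches. Let $\cY$ be a family of irreducible hypersurfaces $Y_s\subset C(f_s)$ of degree $\delta$, with $Y_s\not\subset\cP(f_s)$. If $\Theta_\cY\neq0$, then the identity
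\begin{equation}\label{eq:balanced1}
\delta\,\hT^N=\hT^{N-1}\wedge\pi^*\Theta_\cY\qquad\text{on }\cY
\end{equation}
does not hold.
\end{thmB}

When $N=1$, the identity \eqref{eq:balanced1} is a tautology. When $N\geq2$, it is the condition imposed by a Zariski dense set of parameters at which $Y_s$ is preperiodic.

Our third result is an arithmetic strengthening of the Main Theorem. For $f$ defined over $\Qbar$, let $\hc(f)$ be the infimum of the numbers $\varepsilon$ such that the algebraic points of canonical height at most $\varepsilon$ are Zariski dense in $C(f)$. By Zhang's inequalities \cite{Zha95}, it is comparable to the critical height of \cite{GTV}.

\begin{thmC}
There is $\varepsilon=\varepsilon(N,d)>0$ such that only finitely many non-special classes $[f]\in\cM(\Qbar)$ satisfy $\hc(f)<\varepsilon$.
\end{thmC}

The proofs give no effective bound, and they do not say which special maps are PCF.

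\subsection*{Relation with earlier work}
As in \cite{GTV}, and in its extension by Gauthier and Taflin \cite{GT26} to subvarieties of bounded degree of a general map, the arithmetic input is the equidistribution theorem of Yuan and Zhang \cite{YZ}. Those articles reach a contradiction in an open set of maps with blenders, which an arbitrary subvariety of $\cM$ need not meet. We compare instead the limit measures of different polarizations on a fibre product. This idea comes from the work of Mavraki and Schmidt \cite{MS} and of DeMarco and Mavraki \cite{DM24} on split maps.

Theorem~A is a Liouville argument, as is McMullen's rigidity theorem \cite{McM87}; we apply it to the variance of the Jacobian. The resulting cohomological equation is treated by Liv\v sic's method and by an infinitesimal form of the matching functions of Gogolev and Rodriguez Hertz \cite{GRH}.

Theorem~B starts from the similarity between parameter space and dynamical space, due to Tan Lei \cite{Tan90} and used by Ji and Xie \cite{JX} for the dynamical Andr\'e--Oort conjecture on curves. It yields local foliations along which the equilibrium measure is a product. Product structures of this kind were studied by Dupont and Tapiero, and extended to global foliations of $\PP^2$ in \cite{Tap}. We compare two nearby foliations to obtain a translation symmetry, in the manner of the drift arguments of Ratner and of Benoist and Quint \cite{BQ11}. As in Zdunik's theorem \cite{Zdu90}, a critical point then gives the contradiction.

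\subsection*{Organization}
After the preliminaries of Section~\ref{sec:prelim}, Section~\ref{sec:alg} gives an algebraicity criterion used in both analytic results. Theorems~A and~B are proved in Sections~\ref{sec:A} and~\ref{sec:B}, which do not depend on each other. Section~\ref{sec:main} deduces Theorem~C and the Main Theorem. The last three sections collect consequences, examples and questions, and Appendix~\ref{app:transverse} constructs transverse Misiurewicz parameters.

\section{Preliminaries}\label{sec:prelim}

Balls in $X$ are Euclidean balls in an affine chart, and $D(z,r)$ is a disc in $\CC$. The letters $c$ and $C$ denote positive constants which may change from line to line.

\subsection{Special endomorphisms}

\begin{definition}\label{def:web}
Let $0<r<N$. A \emph{web} of codimension $r$ with $k$ branches is a rational section of the bundle of lines in $\Sym^k\Omega^r_X$ which, near a general point, is the product of the defining forms of $k$ distinct holomorphic foliations of codimension $r$. It is \emph{preserved} by $f$ if it equals its pull-back by $f$.
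\end{definition}

The condition on the section is a constructible condition on its $1$-jet at a general point. It therefore suffices to check it on one nonempty open set.

\begin{lemma}\label{lem:special}
\begin{enumerate}
\item The endomorphisms which preserve a web with at most $2^N$ branches form a constructible set.
\item Those which preserve a pluricanonical form up to a constant form a countable union of constructible sets. They are PCF, with $\deg\PC(f)\leq2(N+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Represent an invariant web by $\Omega\in H^0(X,(\Sym^k\Omega^r_X)(e))$, without zeros in codimension one. Then $f^*\Omega=Q\,\Omega$ for a polynomial $Q$ of degree $(d-1)e$. The inverse of $\bigwedge^rDf$ becomes holomorphic when multiplied by the Jacobian, so $Q$ divides the $k$-th power of the Jacobian. Hence $0\leq e\leq k(N+1)$, and Chevalley's theorem applies.

(2) The first assertion follows by bounding the degrees. Let $\Omega$ be a $k$-canonical form with $f^*\Omega=c\,\Omega$. For a prime divisor $Y$, let $e(Y)$ be the ramification index of $f$ along $Y$, and $a(Y):=1+\ord_Y(\Omega)/k$. Then
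\begin{equation}\label{eq:weights}
a(Y)=e(Y)\,a(f(Y))\qquad\text{and}\qquad\sum_Y(1-a(Y))\deg Y=N+1.
\end{equation}
If $Y$ has infinitely many iterated preimages, one of them has $a=1$, so $1/a(Y)$ is a positive integer. Otherwise $Y$ is totally invariant under an iterate, and $a(Y)=0$. Thus $0\leq a\leq1$, and $a\leq1/2$ on the components of $\PC(f)$.
\end{proof}

In a non-special subvariety $Z$, the classes as in (1) therefore lie in a proper closed subset, and all special classes lie in a countable union of such subsets.

\subsection{Green currents and bifurcation currents}\label{ssec:green}

We refer to \cite{DS10,BB07} for the following facts. Wedge products of closed positive $(1,1)$-currents with continuous potentials are continuous under locally uniform convergence of the potentials, and charge no pluripolar set. The Green current $T$ of $f$ satisfies $f^*T=dT$, and the equilibrium measure $\mu:=T^N$ is mixing. Let $\Lambda:=d^{-N}f_*$ act on functions. If $dd^cu\geq-T$, then $dd^c\Lambda^nu\geq-d^{-n}T$. By compactness of normalized quasi-psh functions and \cite{DNS10}, for every nonempty open set $V$,
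\begin{equation}\label{eq:transfer}
\Bigl\|\Lambda^nu-\int u\,d\mu\Bigr\|_{L^2(\mu)}+\Bigl|\sup_V\Lambda^nu-\int u\,d\mu\Bigr|\leq Cd^{-n},
\end{equation}
where $C$ is independent of $u$ and locally uniform in $f$.

A \emph{family} $(f_s)_{s\in S}$ over a connected manifold is assumed to have homogeneous lifts $F_s$ which depend holomorphically on $s$. We also write $f$ for the induced map of $S\times X$. Let $\omega$ be the Fubini--Study form, and set
\[
G:=\lim d^{-n}\log\|F_s^n\|,\qquad g:=G-\log\|\cdot\|,\qquad\hT:=\omega+dd^cg.
\]
Then $f^*\hT=d\hT$ and $\hT^{N+1}=0$. A \emph{family of hypersurfaces} $\cY$ is defined by irreducible homogeneous polynomials $Q_s$ of a fixed degree $\delta$, holomorphic in $s$. We set
\[
\phi_\cY:=\log|Q_s|-\delta G\qquad\text{and}\qquad L_\cY(s):=\int\phi_\cY\,d\mu_s .
\]
The function $L_\cY$ is continuous, and $dd^cL_\cY=\Theta_\cY$. With $\det DF_s$ in place of $Q_s$, the same formulas define a function $\phi$ and the function $L\geq0$ of the introduction. In particular, if the critical set is a union of families of hypersurfaces, then $dd^cL$ is a positive combination of their bifurcation currents.

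\subsection{Inverse branches}

Let $\hat\mu$ be the natural extension of $\mu$ to the space of backward orbits, or \emph{histories}. A \emph{box} $U\times A$ consists of a ball $U$ and a Borel set $A$ of sequences $a=(h_n)_{n\geq0}$, where $h_n$ is an inverse branch of $f^n$ defined near $\overline U$ and $f\circ h_{n+1}=h_n$. We identify $(x,a)$ with the history $(h_n(x))_n$. Since $f^*\mu=d^N\mu$, the measure $\hat\mu$ restricts on a box to a product $\mu\otimes P$, and the sequences with a given $h_n$ have $P$-measure at most $d^{-Nn}$.

\begin{lemma}[Briend--Duval \cite{BD99}; see \cite{BDM08}]\label{lem:boxes}
There is $\chi>0$ with the following property. Let $\Sigma\supset C(f)$ be a hypersurface, and let $\varepsilon>0$ be small. Almost every history lies in one of countably many boxes $U\times A$, each having a constant $C$ such that, for $x\in U$, $a\in A$ and $0\leq i\leq n$:
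\begin{enumerate}
\item the inverse branch $h_{i,n}$ with $h_n=h_{i,n}\circ h_i$ is defined on the ball of radius $e^{-\varepsilon i}/C$ about $h_i(x)$, with Lipschitz constant at most $Ce^{\varepsilon i-\chi(n-i)}$;
\item $\operatorname{dist}(h_n(x),\Sigma)\geq e^{-\varepsilon n}/C$ and $\prod_{j=1}^n\operatorname{dist}(h_j(x),\Sigma)\geq C^{-n}$.
\end{enumerate}
\end{lemma}

Part (2) follows from (1) and Birkhoff's theorem, as $\log\operatorname{dist}(\cdot,\Sigma)\in L^1(\mu)$. All our boxes are of this kind, and their balls may be shrunk at will. Suppose that $P(A)>0$, and that $E\subset U$ satisfies $\mu(E)>0$. Since $\hat\mu$ is mixing, for all large $n$,
\begin{equation}\label{eq:many}
\#\bigl\{h_n:\ a\in A,\ \mu(E\cap h_n^{-1}(E))>0\bigr\}\geq c\,d^{Nn}.
\end{equation}

\begin{lemma}\label{lem:unramified}
Let $z\notin\cP(f)$, and let $V$ be an open set with $\mu(V)>1/2$. For every large $n$, there is a germ of inverse branch $h$ of $f^n$ at $z$ with $h(z)\in V$.
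\end{lemma}

\begin{proof}
Let $a_n$ be the number of points of $f^{-n}(z)$ at which $f^n$ is unramified, so that $a_{n_0}=d^{Nn_0}$. B\'ezout's theorem, applied to the preimage of a general line through $z$, shows that $C(f)\cap f^{-n}(z)$ has at most $(N+1)(d-1)d^{(N-1)n}$ points. Hence
\[
d^{-Nn}a_n\geq d^{-N(n-1)}a_{n-1}-(N+1)(d-1)d^{N-n},
\]
and $a_n\geq d^{Nn}/2$ by the choice of $n_0$. The exceptional set of $f$ is contained in $f(C(f))$, so the preimages of $z$ equidistribute towards $\mu$ \cite[Section~1.4]{DS10}. For $n$ large, more than half of them lie in $V$.
\end{proof}

\subsection{Repellers}

Let $U$ be a ball and $u$ a potential of $T$ near $\overline U$. Let $u^*\geq u$ be the continuous psh function on $\overline U$ with $u^*=u$ on $\partial U$ and $(dd^cu^*)^N=0$ \cite{BT76}. We set $U^+:=\{u<u^*\}$.

\begin{lemma}\label{lem:plus}
If $U^+\neq\emptyset$, then $\mu(U)>0$. If $\mu(U)>0$, then $\mu(U^+)>0$. If a nonconstant holomorphic function $w$ on $U$ vanishes at a point of $U^+$, then $T^{N-1}\wedge[w=0]\neq0$.
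\end{lemma}

\begin{proof}
The first two assertions follow from uniqueness in the Dirichlet problem and from the domination principle \cite{BT82}. For the third, let $\psi\leq-1$ be smooth and strictly psh near $\overline U$, and set $v:=u^*+\varepsilon\psi$. For $\varepsilon$ small, the open set $O:=\{u<v\}\Subset U$ meets $\{w=0\}$. The comparison principle gives $\int_OT^{N-1}\wedge[w=0]\geq\int_O(dd^cv)^{N-1}\wedge[w=0]>0$.
\end{proof}

\begin{definition}
A \emph{repeller} $(q,U,\gamma)$ consists of a ball $U$ with $\overline U\cap\cP(f)=\emptyset$ and an inverse branch $\gamma$ of an iterate of $f$, defined near $\overline U$, such that $\gamma(\overline U)\subset U$ and the fixed point $q$ of $\gamma$ lies in $U^+$.
\end{definition}

Then $\gamma^n\to q$ uniformly on $U$, and $q\in\Supp\mu$. In a family, a repeller has a continuation $(q(s),U,\gamma_s)$, which is a repeller for all nearby parameters.

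\begin{proposition}\label{prop:transverse}
Let $\cY$ be a family of hypersurfaces over a manifold $S$ of dimension $m\geq1$. Let $R$ be a product of $m-1$ closed positive $(1,1)$-currents on $S$ with continuous potentials, such that $\Theta_\cY\wedge R\neq0$.
\begin{enumerate}
\item There are a parameter $s_0$, a repeller $(q,U,\gamma)$ of $f_{s_0}$, an integer $k\geq1$ and a germ of smooth hypersurface $\cY'\subset f^k(\cY)$ at $(s_0,q)$, transverse to the graph of $q(s)$, such that $s_0\in\Supp(R\wedge[H])$ for $H:=\{s:(s,q(s))\in\cY'\}$.
\item Let $m=1$, and let $\cB\subsetneq\cY$ be an analytic subset. We can arrange that $\cY'$ is the image of the germ of $\cY$ at a point outside $\cB$ near which, in suitable coordinates, $\cY=\{t=0\}$ and $f^k(s,x,t)=(s,x,t^e)$.
\end{enumerate}
\end{proposition}

Related statements are proved in \cite{Duj13,BBD18,Gau}. A proof of this form is given in Appendix~\ref{app:transverse}.

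\section{From measurable to algebraic structures}\label{sec:alg}

In this section $f$ is a single endomorphism.

\begin{proposition}\label{prop:rational}
Let $M\in\mathrm{GL}_{l+1}(\CC(X))$, and let $\sigma\colon X\to\PP^l$ be a measurable map with $\sigma(f(x))=M(x)\sigma(x)$ for $\mu$-almost every $x$. Assume that $\sigma$ agrees, on a set $E$ of positive measure, with a meromorphic map $\sigma_0$ defined on an open set. Then $\sigma$ agrees almost everywhere with a rational map.
\end{proposition}

\begin{proof}
\emph{Step 1: approximation.} Let $\Sigma$ contain the poles of $M^{\pm1}$. After shrinking $E$, there is a box $U\times A$ with $P(A)>0$ and $E\subset U$, such that $\sigma_0$ maps a polydisc containing $\overline U$ holomorphically into an affine chart $\CC^l$. Its Taylor polynomial $\sigma_n$ of degree $n^2$ satisfies $|\sigma_n-\sigma_0|\leq Ce^{-cn^2}$ near $\overline U$. Set $M_n:=(M\circ f^{n-1})\cdots M$.

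Let $h$ be one of the branches counted in \eqref{eq:many}. Its image is small and meets $U$. The projective identity $(M_n\sigma_0)\circ h=\sigma_0$ holds on a set of positive measure, hence on $U$. By Lemma~\ref{lem:boxes}(2), $\|M_n^{\pm1}\circ h\|\leq C^n$. Therefore
\begin{equation}\label{eq:sheets}
(M_n\sigma_n)\circ h\longrightarrow\sigma_0\quad\text{as }n\to\infty,\text{ uniformly on $U$ and in }h.
\end{equation}

\emph{Step 2: $\sigma_0$ is algebraic.} Fix an affine coordinate on $\CC^l$, and let $r_n$ be this coordinate of $M_n\sigma_n$. It is a rational function of degree $O(d^n)$. Let $\Gamma_n$ be the push-forward of its graph by the map $f^n\times\mathrm{Id}$ of $X\times\PP^1$. This divisor has bidegree $(d^{(N-1)n}\deg r_n,\,d^{Nn})$, so the currents $d^{-Nn}[\Gamma_n]$ have bounded mass. By \eqref{eq:many} and \eqref{eq:sheets}, a limit current dominates, over $U$, $c$ times the graph of the same coordinate of $\sigma_0$. By Siu's theorem \cite{Siu74}, the points where its Lelong number is at least $c$ form a proper algebraic subset. So each coordinate of $\sigma_0$ is algebraic over $\CC(X)$. The Zariski closure $W\subset X\times\PP^l$ of the graph of $\sigma_0$ is thus irreducible, and the projection $p\colon W\to X$ has finite degree $k$.

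\emph{Step 3: $k=1$.} Let $\tilde f(x,v):=(f(x),M(x)v)$. By Step~1, $\tilde f^n(W)=W$ for all large $n$, so $\tilde f(W)=W$. On a resolution of $W$, the map $\tilde f$ has the same dynamical degrees as $f$ \cite{DN11}, so its topological degree $d^N$ exceeds the others. By Guedj's theorem \cite{Gue05}, the measures $d^{-Nn}(\tilde f^n)^*p^*\omega^N/k$ converge to a mixing measure which charges no proper subvariety. This limit is $p^*\mu/k$. By ergodicity of $\mu$, the graph of $\sigma$ lies in $W$ up to a null set. It is forward invariant and has measure $1/k$, so $k=1$.
\end{proof}

\begin{proposition}\label{prop:rich}
Assume that $f$ preserves no web with at most $2^N$ branches. Let $w$ be a nonconstant holomorphic function on a connected open set $V$ with $\mu(V)>0$, and let $z\notin\cP(f)$. Consider the covectors $d_z(w\circ h)$, where $h$ runs over the germs at $z$ of inverse branches of iterates with $h(z)\in V$. They are not contained in a union of two hyperplanes of $T_z^*X$.
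\end{proposition}

\begin{proof}
For $x$ outside the grand orbit of $C(f)$, let $\cD_x$ be the set of covectors $d_x(w\circ h)$, where $h$ is a germ at $x$ with $h(x)\in V$ and $f^n\circ h=f^l$ for some $n,l\geq0$. Then $f^*\cD_{f(x)}=\cD_x$. By ergodicity, $\cD_x$ contains a nonzero covector for almost every $x$.

Suppose that $\cD_x$ lies in a union of two hyperplanes for almost every $x$, and let $K_x$ be the intersection of all such unions. It is a union of at most $2^N$ proper subspaces. Indeed, start from $T_x^*X$, and replace a subspace not contained in $K_x$ by its intersections with two hyperplanes whose union contains $K_x$ but not this subspace; the dimension drops at each step. For each irreducible component $K$ of $K_x$, form the span of $\cD_x\cap K$, and keep the spans of maximal dimension $r$. We obtain a measurable invariant field of $k\leq2^N$ subspaces, where $k$ and $r\in[1,N-1]$ are almost everywhere constant. We view it as a line in $\Sym^k\bigwedge^rT_x^*X$. All the germs $h$ come from countably many maps defined on balls. So, on a set of positive measure, each of the $k$ subspaces is spanned by the differentials of $r$ fixed holomorphic functions. By Proposition~\ref{prop:rational}, the field is rational, and it is an invariant web. This is excluded.

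By ergodicity, for almost every $x$ the set $\cD_x$ lies in no union of two hyperplanes. By compactness, finitely many germs $h$ suffice for this, and they suffice at all nearby points. Hence there are $l_0$ and an open set of measure greater than $1/2$ on which the germs with $l\leq l_0$ suffice. By Lemma~\ref{lem:unramified}, an inverse branch $h_0$ of some $f^j$, $j\geq l_0$, sends $z$ into this set. Each $h\circ h_0$ is an inverse branch of $f^{n+j-l}$ at $z$.
\end{proof}

\section{The bifurcation measure: proof of Theorem~A}\label{sec:A}

Choose a smooth irreducible affine variety $S$, closed in some affine space, and an algebraic family over $S$ which induces an \'etale map $S\to\Reg Z$. Set $\ell(s):=\log(3+|s|^2)$. By the Nullstellensatz, $|g|\leq C\ell$, and hence $0\leq L\leq C\ell$.

We assume that $(dd^cL)^m=0$ and seek a contradiction. Let $k\in[0,m-1]$ be maximal with $(dd^cL)^k\neq0$, and set
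\[
R:=(dd^cL)^k\wedge(dd^c\ell)^{m-k-1}\qquad\text{and}\qquad\hR:=\hT^N\wedge\pi^*R.
\]
These are nonzero closed positive currents of bidimension $(1,1)$, and
\begin{equation}\label{eq:null}
dd^cL\wedge R=0,\qquad\hT\wedge\hR=0,\qquad f^*\hR=d^N\hR.
\end{equation}

\subsection{A Liouville property for the variance}

\begin{lemma}\label{lem:liouville}
Let $u$ be continuous and psh on $S$, with $u\leq aL+b\ell+a'$ for constants $a,a',b\geq0$. Then $\int_Sdd^cu\wedge R\leq Cb$, where $C$ depends only on $R$.
\end{lemma}

\begin{proof}
The function $\max(u+t,\,aL+(b+\varepsilon)\ell)$ equals its second argument outside a compact set, and equals $u+t$ on any given compact set when $t$ is large. Stokes' theorem and \eqref{eq:null} give $\int dd^cu\wedge R\leq(b+\varepsilon)\int dd^c\ell\wedge R$. The same comparison, applied to the factors $dd^cL$ one at a time, bounds the last integral by $C\int(dd^c\ell)^m<\infty$.
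\end{proof}

Set $\phi_n:=\sum_{j<n}\phi\circ f^j$, and let $\psi_n$ be the logarithm of the Fubini--Study norm of the Jacobian of $f_s^n$. Then
\begin{equation}\label{eq:phin}
dd^c\phi_n\geq-(N+1)d^n\,\hT\qquad\text{and}\qquad\phi_n=\psi_n+n\log d+(N+1)(g-g\circ f^n).
\end{equation}
Let $V_n(s):=\int(\phi_n-nL)^2d\mu_s$. By \eqref{eq:transfer}, $V_n=n\sigma^2+O(1)$ locally uniformly on $S$, for a locally bounded Borel function $\sigma\geq0$. By \eqref{eq:transfer} and Gordin's theorem (see \cite{DNS10}), the law of $(\phi_n-nL)/\sqrt n$ under $\mu_s$ tends to the centred Gaussian law of variance $\sigma(s)^2$.

\begin{lemma}\label{lem:variance}
For every test function $\kappa$ on $S$, we have $\int\sigma^2\,dd^c\kappa\wedge R=0$. Moreover $dL\wedge d^cL\wedge R=0$.
\end{lemma}

\begin{proof}
We first bound the negative part of $\phi_n$, uniformly in $n$ and $s$:
\begin{equation}\label{eq:negative}
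\int\phi_n^-\,d\mu_s\leq C\ell(s).
\end{equation}
Let $T_n:=d^{-n}(f_s^n)^*\omega$. Since $T_n^N=d^{-Nn}e^{2\psi_n}\omega^N$, we have $\int\psi_n^-\,T_n^N\leq1$, so $\int\phi_n^-\,T_n^N\leq C\ell$ by \eqref{eq:phin}. Next, $T_s-T_n=dd^c(d^{-n}g\circ f^n)$. Integration by parts therefore gives $|\int u\,(T_s^N-T_n^N)|\leq C\ell$ whenever $dd^cu\geq-(N+1)d^nT_s$. We apply this to $u=\phi_n^+$ and $u=\phi_n$, and obtain \eqref{eq:negative}.

The function $u_n(s):=\int\max(\phi_n,nL)\,d\mu_s$ is continuous. It is psh by \eqref{eq:phin}, because $\hT^{N+1}=0$, and $u_n\leq2nL+C\ell$ by \eqref{eq:negative}. Fix $t\geq0$, and set
\[
w_n:=\frac{\max(u_n,\,nL+t\sqrt n)-nL}{\sqrt n}.
\]
By Lemma~\ref{lem:liouville} and \eqref{eq:null}, $dd^cw_n\wedge R$ is a positive measure of mass at most $C/\sqrt n$. By the central limit theorem and the bound on $V_n$, the functions $w_n$ are locally uniformly bounded and converge pointwise to $\max(\sigma/\sqrt{2\pi},t)$. Hence $\int(\sigma-t)^+dd^c\kappa\wedge R=0$ for every $t\geq0$. Integration in $t$ gives the first assertion.

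Lemma~\ref{lem:liouville}, with $b=0$, also gives $dd^c(L-t)^+\wedge R=0$. Integrating in $t$, we get $dd^c(L^2)\wedge R=0$, which is the second assertion.
\end{proof}

\subsection{A cohomological equation}

Choose a coordinate function $z_1$ on $S$ such that the measure $\rho:=i\,dz_1\wedge d\bar z_1\wedge R$ is nonzero, and a test function $\kappa\geq0$ with $\kappa\rho\neq0$.

\begin{lemma}\label{lem:energy}
The integrals $\int\kappa\,d\psi_n\wedge d^c\psi_n\wedge\hR$, taken outside the critical set of $f^n$, are bounded independently of $n$.
\end{lemma}

\begin{proof}
If $u$ is locally a difference of continuous psh functions, set $\cE(u):=\int\kappa\,du\wedge d^cu\wedge\hR$, which is finite. Let $v_t:=\max(\phi_n-nL+t,0)$. By \eqref{eq:null} and \eqref{eq:phin}, $dd^cv_t\wedge\hR\geq0$. Therefore
\[
2\cE(v_t)\leq\int\kappa\,dd^c(v_t^2)\wedge\hR=\int_S\Bigl(\int v_t^2\,d\mu_s-t^2\Bigr)dd^c\kappa\wedge R.
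\]
As $t\to\infty$, the right-hand side tends to $\int V_n\,dd^c\kappa\wedge R$, which is bounded in $n$ by Lemma~\ref{lem:variance}. The open sets $\{v_t>0\}$ exhaust the complement of the critical set of $f^n$, and on them
\[
d\psi_n=dv_t+n\,dL-(N+1)\,d(g-g\circ f^n).
\]
We conclude by the triangle inequality, since $\cE(L)=0$ and $\cE(g\circ f^n)=\cE(g)$.
\end{proof}

Fix an affine chart of $X$, and let $J$ be the Jacobian determinant of $f_s$ in this chart. A dot denotes the derivative with respect to $s$ along a given tangent vector $\xi$.

\begin{proposition}\label{prop:coboundary}
There are a parameter $s$ with $f_s$ not special, a vector $\xi\in T_sS\setminus\{0\}$, a measurable vector field $\zeta$ and a measurable function $B$ on $X$ such that, $\mu_s$-almost everywhere,
\begin{equation}\label{eq:coboundary}
\zeta\circ f_s=Df_s\cdot\zeta+\dot f\qquad\text{and}\qquad\frac{\dot J+dJ(\zeta)}{J}=B\circ f_s-B.
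\end{equation}
\end{proposition}

\begin{proof}
The measure $\hat\rho:=i\,dz_1\wedge d\bar z_1\wedge\hR=\int\mu_s\,d\rho(s)$ is $f$-invariant. By the Cauchy--Schwarz inequality for the positive current $\hR$, there is a measurable vector field $v$ of type $(1,0)$ on $S\times X$ such that, for every continuous $(1,0)$-form $\theta$,
\[
i\,\theta\wedge d\bar z_1\wedge\hR=\theta(v)\,\hat\rho\qquad\text{and}\qquad|\theta(v)|^2\,\hat\rho\leq i\,\theta\wedge\bar\theta\wedge\hR.
\]
Taking forms $\theta$ pulled back from $S$, we see that $v=(\xi(s),\zeta(s,x))$ with $dz_1(\xi)=1$. By \eqref{eq:null}, $Df\cdot v=v\circ f$ almost everywhere. This is the first equation.

It follows that $\partial\psi_n(v)$ is the $n$-th Birkhoff sum of $\partial\psi_1(v)$. These sums are bounded in $L^2(\kappa\hat\rho)$ by Lemma~\ref{lem:energy}. Taking a weak limit of their Ces\`aro means shows that $\partial\psi_1(v)$ is a coboundary. In the affine chart, $\psi_1-\log|J|$ is the coboundary of a smooth function, which gives the second equation. Finally, $\rho$ does not charge the special parameters, by Lemma~\ref{lem:special}, and we choose $s$ by Fubini's theorem.
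\end{proof}

\subsection{Conclusion of the proof}

We fix $s$, $\xi$, $\zeta$ and $B$ as in Proposition~\ref{prop:coboundary}, and omit $s$ from the notation. We use boxes for a hypersurface $\Sigma$ which contains the hyperplane at infinity and its preimage, with $\varepsilon$ much smaller than $\chi$.

\begin{lemma}\label{lem:livsic}
Let $U\times A$ be a box. For $a\in A$, the series $\alpha_a:=\sum_{j\geq1}h_j^*(dJ/J)$ defines a closed holomorphic $1$-form on $U$. For $P$-almost every $a$, the function $B-\alpha_a(\zeta)$ agrees $\mu$-almost everywhere on $U$ with a holomorphic function.
\end{lemma}

\begin{proof}
The series converges by Lemma~\ref{lem:boxes}. Each $h_j$ continues holomorphically to nearby parameters, and differentiating $f\circ h_j=h_{j-1}$ gives
\[
\dot h_j=-\sum_{i=1}^j\bigl(Dh_{i,j}\cdot(Df)^{-1}\dot f\bigr)\circ h_i .
\]
The map in parentheses is bounded by $Ce^{O(\varepsilon)j-\chi(j-i)}$ on a ball of radius $e^{-O(\varepsilon)i}/C$ about $h_i(x)$, and $\|Dh_i\|\leq Ce^{O(\varepsilon)i-\chi i}$. By the Cauchy estimates, $|\dot h_j|\leq Ce^{O(\varepsilon)j}$ and $\|D\dot h_j\|\leq Ce^{O(\varepsilon)j-\chi j}$. Hence the holomorphic functions
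\[
\beta_n:=\sum_{j=1}^n\Bigl(\frac{\dot J}{J}\circ h_j+\Bigl(\frac{dJ}{J}\Bigr)_{h_j}(\dot h_j)\Bigr)
\]
have uniformly convergent differentials on $U$. By \eqref{eq:coboundary}, almost everywhere on $U$ we have $\zeta\circ h_j=Dh_j\cdot\zeta+\dot h_j$, and
\begin{equation}\label{eq:telescope}
B-B\circ h_n=\beta_n+\sum_{j=1}^nh_j^*(dJ/J)(\zeta).
\end{equation}

By Lusin's theorem, $B$ is continuous on a compact set $K$ with $\mu(K)>1/2$. For almost every $a$ and almost every $x\in U$, the point $h_n(x)$ lies in $K$ for a set of $n$ of density $\mu(K)$. For two such points $x,x'$, we get $B(h_n(x))-B(h_n(x'))\to0$ along a subsequence. Subtracting \eqref{eq:telescope} at $x'$ from \eqref{eq:telescope} at $x$ shows that $B-\alpha_a(\zeta)$ differs by a constant from $\lim_n(\beta_n-\beta_n(x'))$.
\end{proof}

\begin{proof}[End of the proof of Theorem~A]
The covector $\alpha_a(x)$ depends only on the history $(x,a)$. Let $\mathcal A_x\subset T_x^*X$ be the smallest affine subspace which contains it for almost every history of $x$. Extending histories by one step gives $f^*\mathcal A_{f(x)}\supset\mathcal A_x+dJ/J$. By ergodicity, $r:=\dim\mathcal A_x$ is almost everywhere constant, and the inclusion is an equality.

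With positive probability, $r+1$ independent histories of $x$ give affinely independent points of $\mathcal A_x$. There are countably many boxes. So Fubini's theorem provides sequences $a_0,\dots,a_r$, defined on a common ball and satisfying the conclusion of Lemma~\ref{lem:livsic}, such that $\mathcal A_x$ is the affine hull of the $\alpha_{a_i}(x)$ on a set of positive measure. There are three cases.

\emph{Case $0<r<N$.} The direction of $\mathcal A_x$ is an invariant field of subspaces, spanned on a set of positive measure by the closed forms $\alpha_{a_i}-\alpha_{a_0}$. By Proposition~\ref{prop:rational}, it defines an invariant foliation. So $f$ is special.

\emph{Case $r=0$.} By Proposition~\ref{prop:rational}, there is a closed rational $1$-form $\alpha$ with $f^*\alpha=\alpha+dJ/J$. Its residue divisor $D$ satisfies $f^*D=D+\operatorname{div}J$. Applying a $\QQ$-linear projection $\CC\to\QQ$ to the coefficients, we may assume that $D$ is a $\QQ$-divisor. Its degree is zero, so $lD=\operatorname{div}u$ for an integer $l\geq1$ and a rational function $u$. Then $u\circ f$ is a constant multiple of $uJ^l$, and $f$ preserves $u^{-1}(dx_1\wedge\dots\wedge dx_N)^l$ up to a constant. So $f$ is special.

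\emph{Case $r=N$.} By Lemma~\ref{lem:livsic}, the $N$ functions $(\alpha_{a_i}-\alpha_{a_0})(\zeta)$ agree almost everywhere with holomorphic functions. Thus $\zeta$ agrees with a meromorphic vector field on a set of positive measure, and it is rational by Proposition~\ref{prop:rational}. By \eqref{eq:coboundary}, its polar divisor $D$ satisfies $f^*D\leq D$, so $D=0$. Then $\dot f=\zeta\circ f-Df\cdot\zeta$ is tangent to the conjugacy class of $f$. This is impossible, as $\xi\neq0$ and $S\to\cM$ is an immersion.

Each case gives a contradiction.
\end{proof}

\section{Balanced hypersurfaces: proof of Theorem~B}\label{sec:B}

\subsection{Admissible functions}

Let $T$ be a closed positive $(1,1)$-current with continuous potentials on a connected $N$-dimensional manifold. A nonconstant holomorphic function $w$ is \emph{admissible} for $T$, with \emph{transverse measure} $\tau$, if $\tau$ is a positive Radon measure on the image of $w$ and
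\[
T^N=T^{N-1}\wedge w^*\tau,\qquad\text{where }w^*\tau:=\int[w=t]\,d\tau(t).
\]
For the Green current, admissibility is preserved by composition with inverse branches.

\begin{lemma}\label{lem:limit}
Let $T_n\to T$, with locally uniform convergence of continuous potentials. Let $w_n$ be admissible for $T_n$, with transverse measure $\tau_n$. Assume that $w_n$ converges to a nonconstant function $w$ with $T^{N-1}\wedge[w=0]\neq0$. There is $r>0$, depending only on $T$ and $w$, such that $\tau_n$ converges weakly on $D(0,r)$. The limit is the unique measure $\tau$ with $T^N=T^{N-1}\wedge w^*\tau$ on $\{|w|<r\}$.
\end{lemma}

\begin{proof}
For a test function $\kappa$, the continuous functions $I_n(t):=\int\kappa\,T_n^{N-1}\wedge[w_n=t]$ converge uniformly to the function $I$ defined in the same way by $T$ and $w$. We have $(w_n)_*(\kappa T_n^N)=I_n\tau_n$. Choose $\kappa\geq0$ and $r$ with $I>0$ on $\overline{D(0,r)}$. Then $\tau_n\to w_*(\kappa T^N)/I$ on $D(0,r)$, and this formula also gives uniqueness. We conclude by passing to the limit for an arbitrary $\kappa$ supported in $\{|w|<r\}$.
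\end{proof}

\begin{lemma}\label{lem:doubling}
Let $V'\Subset V$ be connected open sets and $o\in V'$. Let $a_n$ be holomorphic functions on $V$ with $a_n(o)=0$ and $\|d_oa_n\|\geq c^n$. Assume that $\sup_V|a_{n+l}|\leq C\sup_{V'}|a_n|$ for a fixed $l$. Then a subsequence of $a_n/\sup_{V'}|a_n|$ converges on $V$ to a nonconstant function.
\end{lemma}

\begin{proof}
The numbers $\varepsilon_n:=\sup_{V'}|a_n|$ decay at most exponentially, so $\varepsilon_{n-l}/\varepsilon_n$ is bounded along a subsequence. There $a_n/\varepsilon_n$ is bounded on $V$. Every limit vanishes at $o$ and has maximum modulus $1$ on $\overline{V'}$.
\end{proof}

The final contradiction will come from the following elementary fact.

\begin{lemma}\label{lem:lines}
Let $e\geq2$ be an integer, $0<|\lambda|<1$ and $\alpha>0$. Let $\tau$ be a nonzero positive Radon measure on $\CC$ with $\tau(\lambda A)=|\lambda|^\alpha\tau(A)$ for all Borel sets $A$, and let $\tau'$ be its pull-back by $t\mapsto t^e$. Then $\tau$ and $\tau'$ cannot each be invariant under a real line of translations.
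\end{lemma}

\begin{proof}
Suppose that $\tau$ is invariant under $\RR b$ and $\tau'$ under $\RR a$. Then $\tau(D(z,r))\asymp r^\alpha$ for $z\in\RR b$, and $\tau'(D(t,r))\asymp r^{e\alpha}$ for $t\in\RR a$. The second estimate gives $\tau(D(z,r))\asymp r^{e\alpha}$ as $r\to0$, locally uniformly for $z\in\RR_{>0}a^e$. Hence $a^e\notin\RR b$, and this estimate holds on the open half-plane $\RR b+\RR_{>0}a^e$. Covering and packing a square by discs gives $e\alpha=2$, so $\alpha\leq1$.

The $r$-neighbourhood of the segment $[b,2b]$ therefore has $\tau$-mass at least $cr^{\alpha-1}\geq c$, and $\tau([b,2b])>0$. A lift of this segment is a segment charged by $\tau'$ and not parallel to $a$. Its translates by $[0,a]$ are disjoint, have equal mass and stay in a compact set. This is impossible.
\end{proof}

\subsection{Misiurewicz configurations}

In the rest of this section, $f$ and $\cY$ are as in Theorem~B, and we assume that $\Theta_\cY\neq0$ and that \eqref{eq:balanced1} holds.

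A \emph{configuration} consists of a parameter $s_0$, a point $x_0\in Y_{s_0}\setminus\cP(f_{s_0})$, a repeller $(q,U,\gamma)$ and an integer $k$ with $f_{s_0}^k(x_0)=q$, subject to two conditions. First, in suitable local coordinates, $\cY=\{t=0\}$ and $f^k(s,x,t)=(s,x,t^e)$ with $e\geq2$. Second, the image $\cY'$ of this germ of $\cY$ is transverse to the graph of $q(s)$. Configurations exist by Proposition~\ref{prop:transverse}, since $\cY$ is critical.

In the fibre over $s_0$, we write $(x,t)$ for the coordinates centred at $x_0$ and $(x,\eta)$ for those centred at $q$, so that $\eta\circ f^k=t^e$. We call the line spanned by $d_q\eta$ the \emph{conormal} of the configuration.

\begin{lemma}\label{lem:similarity}
Consider a configuration at $s_0$.
\begin{enumerate}
\item At every point $z\notin\cP(f_{s_0})$, the differentials of the germs which are admissible for $T_{s_0}$ are not contained in a union of two hyperplanes.
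\item Let $(q',U',\gamma')$ be a repeller of $f_{s_0}$, and $K\subsetneq T^*_{q'}X$ a subspace. There are configurations at parameters $s_n\to s_0$ whose repellers continue $(q',U',\gamma')$, and whose conormals converge to a line not contained in $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $s_0=0$, and let $\gamma$ be a branch of $f^{-p}$. By transversality, for $n$ large the condition $(s,\gamma_s^n(y))\in\cY'$ defines a holomorphic function $s=\sigma_n(y)$ on $U$, and $\sigma_n\to0$ uniformly. We have $\sigma_n(q)=0$, the covector $d_q\sigma_n$ is a fixed nonzero multiple of $d_q(\eta\circ\gamma^n)$, and $\sigma_{n+1}(y)=\sigma_n(\gamma_{\sigma_{n+1}(y)}(y))$. By Lemma~\ref{lem:doubling}, along a subsequence and for suitable $\varepsilon_n>0$, the functions $w_n:=\sigma_n/\varepsilon_n$ converge to a nonconstant function $w$ with $w(q)=0$.

(1) We transport \eqref{eq:balanced1} to $\cY'$ by $f^k$, and pull it back by $y\mapsto(\sigma_n(y),\gamma^n_{\sigma_n(y)}(y))$. The pull-back of $d^{pn}\hT$ by this map is the pull-back $T_n$ of $\hT$ by $y\mapsto(\sigma_n(y),y)$. So $w_n$ is admissible for $T_n$, and the potentials of $T_n$ converge to those of $T_{s_0}$. By Lemmas~\ref{lem:plus} and~\ref{lem:limit}, $w$ is admissible on a neighbourhood of $q\in\Supp\mu_{s_0}$. We conclude by Proposition~\ref{prop:rich}.

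(2) By Proposition~\ref{prop:rich}, there is an inverse branch $h$ at $q'$ with $h(q')\in U$ and $d_{q'}(w\circ h)\notin K$. Let $h_s$ be its continuation. Near $(0,q')$, the hypersurface $\{s=\sigma_n(h_s(z))\}$ is the biholomorphic image, under an iterate of $f$, of a piece of $\cY'$ close to $(0,q)$. It meets the graph of $q'(s)$ transversely at a parameter $s_n\to0$. The conormal there is spanned by $d(w_n\circ h_{s_n})$, which tends to $d_{q'}(w\circ h)$.
\end{proof}

\begin{lemma}\label{lem:proximal}
There is a configuration such that $D_q\gamma$ has a simple eigenvalue $\lambda$, larger in modulus than all the others, whose eigenvector $v$ satisfies $d_q\eta(v)\neq0$.
\end{lemma}

\begin{proof}
Start from any configuration, and let $\rho_0<1$ be the spectral radius of $D_q\gamma$. Choose $\rho\in(\rho_0^2,\rho_0)$ which is not the modulus of an eigenvalue. The generalized eigenspaces in $T_q^*X$ for the eigenvalues of modulus less than $\rho$ span a proper subspace, which depends continuously on $s$. By Lemma~\ref{lem:similarity}(2), we may pass to a nearby configuration whose conormal is not in this subspace. Then
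\begin{equation}\label{eq:rates}
\|d_q(\eta\circ\gamma^n)\|\geq c\rho^n\qquad\text{and}\qquad\sup_U\|D\gamma^n\|=o(\rho^{n/2}).
\end{equation}
By Lemma~\ref{lem:doubling}, along a subsequence, $\eta\circ\gamma^n/\varepsilon_n$ converges on $U$ to a nonconstant function $w$, where $\varepsilon_n\to0$ and $\varepsilon_n\geq c\rho^n$.

Choose a ball $V\Subset U$ with $\mu(V)>0$ such that $w$ and $dw$ do not vanish on $\overline V$. By Lemma~\ref{lem:plus} and Proposition~\ref{prop:rich}, there is an inverse branch $h$ at $x_0$ with $h(x_0)\in V^+$ and $\partial_t(w\circ h)(x_0)\neq0$. For $n$ large, the map
\[
\gamma_n:=h\bigl(x\circ\gamma^n,\ (\eta\circ\gamma^n)^{1/e}\bigr)
\]
is an inverse branch of an iterate, defined near $\overline V$. It tends to the constant $h(x_0)$, so it defines a repeller $(q_n,V,\gamma_n)$. By \eqref{eq:rates}, and since $e\geq2$,
\[
\varepsilon_n^{-1/e}D_{q_n}\gamma_n\longrightarrow\partial_th(x_0)\otimes d_{h(x_0)}(w^{1/e}).
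\]
The limit has rank one and nonzero trace. So, for $n$ large, $D_{q_n}\gamma_n$ has a simple dominant eigenvalue, and this persists at nearby parameters. We apply Lemma~\ref{lem:similarity}(2) to this repeller and to the annihilator of the dominant eigenvector.
\end{proof}

\subsection{Translation symmetries}

We fix a configuration as in Lemma~\ref{lem:proximal}, with $\gamma$ a branch of $f^{-p}$, and work with the single map $f=f_{s_0}$. Normalize $v$ by $d_q\eta(v)=1$. Replacing $x$ by $x-dx(v)\eta$ at $q$, and by $x-dx(v)t^e$ at $x_0$, we may assume that $d_qx(v)=0$. The usual proof of the theorem of K\oe nigs gives a holomorphic function $y$ on $U$, with $y\circ\gamma=\lambda y$ and $d_qy(v)=1$, such that
\begin{equation}\label{eq:koenigs}
\lambda^{-n}a\circ\gamma^n\longrightarrow d_qa(v)\,y\qquad\text{for every germ $a$ with }a(q)=0.
\end{equation}
Thus $(x,y)$ is a chart at $q$. On a small polydisc, the inverses $\theta_n$ of $(x,\lambda^{-n}\eta\circ\gamma^n)$ converge to the inverse $\theta$ of $(x,y)$. Let $\nu$ be the measure $T^{N-1}\wedge[y=0]$, read in the coordinate $x$. By Lemma~\ref{lem:plus} and the invariance of $\{y=0\}$ under $\gamma$, we have $0\in\Supp\nu$.

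We treat the points $q$ and $x_0$ together. Let $j\in\{1,e\}$. If $j=1$, set $o:=q$, $t:=\eta$ and $k_j:=0$. If $j=e$, set $o:=x_0$ and $k_j:=k$. Choose $\lambda_j$ with $\lambda_j^j=\lambda$, and set $\varpi(x,t):=(x,t^j)$. On a polydisc $\Delta$ of small radius $r_0$ about $0$, the formula
\[
\Psi_n(x,t):=\bigl(x\circ\gamma^n\circ\theta_n(x,t^j),\ \lambda_j^nt\bigr)
\]
defines open embeddings into $X$, whose images shrink to $o$. They satisfy $f^{k_j}\circ\Psi_n=\gamma^n\circ\theta_n\circ\varpi$, so that
\[
T_n:=d^{k_j+pn}\,\Psi_n^*T=\varpi^*\theta_n^*T\longrightarrow T_\infty:=\varpi^*\theta^*T,
\]
with uniform convergence of the potentials. Moreover $T_\infty^{N-1}\wedge[t=0]=\nu$.

Call an admissible germ $w$ at $o$ \emph{normalized} if $w(o)=0$ and $\partial_tw(o)=1$. By Lemma~\ref{lem:similarity}(1), there is such a germ $w$. Applying the lemma again, to the hyperplane annihilating $\partial_t$ and to a hyperplane containing $d_ow$, we find a normalized germ $w'$ with $d_ow'\neq d_ow$. This is where we use that $N\geq2$.

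By \eqref{eq:koenigs}, $x\circ\gamma^n=o(\lambda^n)$, so $w_n:=\lambda_j^{-n}w\circ\Psi_n\to t$. If $\tau_w$ is the transverse measure of $w$, then $w_n$ is admissible for $T_n$, with transverse measure
\[
\tau_{w,n}(A):=d^{k_j+pn}\,\tau_w(\lambda_j^nA).
\]
By Lemma~\ref{lem:limit}, $\tau_{w,n}$ converges near $0$ to a measure $\tau_j$ which does not depend on the normalized germ $w$. Since $\tau_{w,n+1}(A)=d^p\tau_{w,n}(\lambda_jA)$, the convergence holds on all of $\CC$, and
\begin{equation}\label{eq:homogeneous}
\tau_j(\lambda_jA)=d^{-p}\,\tau_j(A).
\end{equation}
The measure $\tau_1$ is nonzero because $q\in\Supp\mu$. By the uniqueness in Lemma~\ref{lem:limit} and by \eqref{eq:homogeneous}, $\tau_e$ is the pull-back of $\tau_1$ by $t\mapsto t^e$. In view of Lemma~\ref{lem:lines}, the next proposition gives a contradiction and completes the proof of Theorem~B.

\begin{proposition}\label{prop:drift}
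For $j\in\{1,e\}$, the measure $\tau_j$ is invariant under a real line of translations.
\end{proposition}

\begin{proof}
\emph{Step 1: the gap between two leaves.} Set $w_n':=\lambda_j^{-n}w'\circ\Psi_n$. For $n$ large, $(x,w_n)$ is a chart on a fixed neighbourhood of $\{|x|\leq r_0/2,\ t=0\}$. Let $a_n(x)$ be the value of $w_n'$ at the point with coordinates $(x,0)$ in this chart. Then $a_n\to0$ and $a_n(0)=0$. Moreover $\|d_0a_n\|\geq c^n$, since $d_ow'$ does not vanish on $\ker d_ow$ and $\|(D_0\Psi_n)^{-1}\|\leq C^n$. The identity
\[
\Psi_{n+l}(x,t)=\Psi_n\bigl(x\circ\gamma^l\circ\theta_{n+l}(x,t^j),\ \lambda_j^lt\bigr)
\]
shows that $\Psi_{n+l}(\Delta)\subset\Psi_n(\frac14\Delta)$ for a fixed large $l$. Hence
\[
\sup_{|x|<r_0/2}|a_{n+l}|\leq|\lambda_j|^{-l}\sup_{|x|<r_0/4}|a_n|.
\]
By Lemma~\ref{lem:doubling}, there are integers $l_n\to\infty$ such that, along a subsequence, $\lambda_j^{-l_n}a_n$ converges to a nonconstant function $a$ on $\{|x|<r_0/2\}$.

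\emph{Step 2: magnifying the gap.} We use the coordinates $(x,z)$, where $z:=\lambda_j^{-l_n}w_n$. As $\partial w_n'/\partial w_n\to1$, the functions $z_n':=\lambda_j^{-l_n}w_n'$ converge to $z+a(x)$, locally uniformly on $\{|x|<r_0/2\}\times\CC$. The potentials of $T_n$ converge to a potential of $T_\infty|_{t=0}$, which depends on $x$ alone. Since $w_n$ and $w_n'$ are both admissible for $T_n$,
\[
T_n^{N-1}\wedge z^*\tau_{w,n+l_n}=d^{pl_n}T_n^N=T_n^{N-1}\wedge(z_n')^*\tau_{w',n+l_n}.
\]
Both transverse measures tend to $\tau_j$. In the limit, for every test function $\kappa$,
\[
\iint\kappa(x,z)\,d\nu(x)\,d\tau_j(z)=\iint\kappa(x,z-a(x))\,d\nu(x)\,d\tau_j(z).
\]
So $\tau_j$ is invariant under translation by $a(x)$ for $\nu$-almost every $x$. As $\nu$ charges no level set of $a$, the closed group of translations which preserve $\tau_j$ is uncountable. It therefore contains a real line.
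\end{proof}

\section{Proofs of Theorem~C and of the Main Theorem}\label{sec:main}

\subsection{Reduction to one parameter}

Let $\cY_1,\dots,\cY_m$ be families of hypersurfaces over a manifold $S$ of dimension $m$, with bifurcation currents $\Theta_i$, and let $\delta$ be the degree of the fibres of $\cY_1$. On a fibre product, $\hT_i$ denotes the pull-back of $\hT$ by the $i$-th projection. We say that $(\cY_1,\dots,\cY_m)$ is \emph{balanced} if $\Theta_1\wedge\dots\wedge\Theta_m\neq0$ and
\begin{equation}\label{eq:balanced}
(\delta\,\hT_1-\pi^*\Theta_1)\wedge\hT_1^{N-1}\wedge\hT_2^N\wedge\dots\wedge\hT_m^N=0\qquad\text{on }\cY_1\times_S\dots\times_S\cY_m .
\end{equation}
For $m=1$ this is \eqref{eq:balanced1}. The identity may be checked outside any nowhere dense analytic subset.

\begin{lemma}\label{lem:slice}
If $m\geq2$ and $(\cY_1,\dots,\cY_m)$ is balanced, then $(\cY_1,\dots,\cY_{m-1})$ is balanced over some locally closed smooth hypersurface $H\subset S$.
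\end{lemma}

\begin{proof}
Apply Proposition~\ref{prop:transverse}(1) to $\cY_m$ and $R:=\Theta_1\wedge\dots\wedge\Theta_{m-1}$. Then $R|_H\neq0$. Since $f^*\hT=d\hT$, the identity \eqref{eq:balanced} also holds with $\cY'$ in place of $\cY_m$. Choose coordinates $s=(s',s_m)$ with $H=\{s_m=0\}$, and let $\gamma$ be a branch of $f^{-p}$. By transversality, the condition $(s,\gamma_s^n(y))\in\cY'$ defines a function $s_m=\sigma_n(s',y)$ for $y\in U$, and $\sigma_n\to0$ uniformly.

Let $(s,u)$ be coordinates on $\cY_1\times_S\dots\times_S\cY_{m-1}$, near a point over $H$ at which the projection to $S$ is a submersion. We write the identity in the coordinates $(s',u,y)$, and multiply it by $d^{Npn}$. The current $d^{pn}\hT_m$ is the pull-back of $\hT$ by $(s',y)\mapsto((s',\sigma_n),y)$, so all the potentials converge uniformly. In the limit, the left-hand side of \eqref{eq:balanced} for $(\cY_1,\dots,\cY_{m-1})$ over $H$ has zero product with $\hT^N|_{H\times U}$. We integrate over $y$ and use that $\mu_s(U)>0$.
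\end{proof}

\subsection{Equidistribution}

A sequence in an irreducible variety is \emph{generic} if every proper subvariety contains only finitely many of its terms.

\begin{theorem}[Yuan--Zhang {\cite[Theorem~6.2.3]{YZ}}]\label{thm:YZ}
Consider an algebraic family of polarized endomorphisms over a quasi-projective variety, with fibred Green current $\mathbf T$, and an irreducible subvariety $\cZ$ of the total space, all defined over a number field $K\subset\CC$. Assume that the measure $\mathbf T^{\dim\cZ}$ is nonzero on $\cZ$. If a generic sequence in $\cZ(\Qbar)$ has canonical heights tending to $0$, then its Galois orbits over $K$ equidistribute towards this measure, normalized to have mass one.
\end{theorem}

\begin{proposition}\label{prop:key}
Let $Z\subset\cM$ be an irreducible subvariety of dimension $m\geq1$, defined over $\Qbar$. If $\hc$ tends to $0$ along a generic sequence in $Z(\Qbar)$, then $Z$ is special.
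\end{proposition}

\begin{proof}
Suppose that $Z$ is not special. Choose a family over $S$ as in Section~\ref{sec:A}, defined over a number field. After passing to a finite cover and to a Zariski open subset, the critical set is a union of families of hypersurfaces, and no $f_s$ preserves a web with at most $2^N$ branches (Lemma~\ref{lem:special}). All but finitely many terms of the given sequence lift to a generic sequence $(s_n)$ in $S$.

\emph{Step 1: choice of the components.} By Theorem~A, there are critical components $\cY_1,\dots,\cY_m$, not necessarily distinct, with $\Theta_1\wedge\dots\wedge\Theta_m\neq0$. If $\cY_1=f^j(\cY)$ for a critical component $\cY$ with fibres of degree $\delta'$, and $j\geq1$, then $\Theta_\cY/\delta'=d^{-j}\Theta_1/\delta$ by the projection formula. We may then replace $\cY_1$ by $\cY$. The same formula shows that this process never returns to a component, so it stops. After shrinking $S$, no fibre of $\cY_1$ is contained in $\cP(f_s)$.

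\emph{Step 2: varying the polarization.} Set $\cY_0:=\cY_1$ and $\cZ:=\cY_0\times_S\dots\times_S\cY_m$. This variety is irreducible, of dimension $N(m+1)-1$. In its fibre over $s_n$, the points whose coordinates have canonical height at most $\hc(f_{s_n})+1/n$ are Zariski dense. Hence $\cZ$ contains a generic sequence along which the heights of all the coordinates tend to $0$.

For positive integers $a_0,\dots,a_m$, the diagonal action of $f_s$ on $X^{m+1}$ is polarized by $\mathcal O(a_0,\dots,a_m)$, with Green current $\sum a_i\hT_i$. Since $\hT_i^{N+1}=0$, the top power of this current on $\cZ$ is a positive multiple of
\[
\sum_{i=0}^ma_i^{-1}\nu_i,\qquad\text{where }\nu_i:=\hT_i^{N-1}\wedge\bigwedge_{j\neq i}\hT_j^N .
\]
By the projection formula, $\pi_*\nu_0=\delta\,\Theta_1\wedge\dots\wedge\Theta_m\neq0$. So Theorem~\ref{thm:YZ} applies to the same sequence for every choice of the $a_i$. It follows that all the $\nu_i$ are multiples of one probability measure. By symmetry, $\nu_0$ and $\nu_1$ have the same mass, so $\nu_0=\nu_1$. Integrating this equality along the fibres of $\cY_0$ gives \eqref{eq:balanced}.

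\emph{Step 3: conclusion.} We apply Lemma~\ref{lem:slice} $m-1$ times, and obtain a disc in $S$ over which $\cY_1$ is balanced. This contradicts Theorem~B.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Otherwise there is a sequence of distinct non-special classes along which $\hc\to0$. Let $Z$ be a minimal closed subset of $\cM$, defined over $\Qbar$, which contains infinitely many of them. It is irreducible, of positive dimension, and these classes form a generic sequence in it. By Proposition~\ref{prop:key}, all but finitely many of them are special, a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Preperiodic points are Zariski dense in every preperiodic subvariety \cite[Theorem~5.1]{Fak03}, so $\hc$ vanishes on PCF maps defined over $\Qbar$. By Theorem~C, it remains to show that the class of a non-special PCF map $f$ lies in $\cM(\Qbar)$.

Let $Z$ be the smallest subvariety defined over $\Qbar$ which contains $[f]$, and suppose that $\dim Z\geq1$. The map $f$ satisfies a relation $f^u(C(f))\subset f^v(C(f))$ with $u>v\geq1$. This relation defines a constructible set over $\QQ$, all of whose members are PCF (see the proof of \cite[Proposition~8.3]{Le26}). So a dense Zariski open subset of $Z$ consists of PCF classes, and $Z$ is special by Proposition~\ref{prop:key}. But the conjugates of $[f]$ under $\operatorname{Aut}(\CC/\Qbar)$ are Zariski dense in $Z$, and none of them is special.
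\end{proof}

\section{Consequences}\label{sec:consequences}

\begin{corollary}\label{cor:uniform}
There are a number field $K$ and an integer $B$, depending only on $N$ and $d$, such that every non-special PCF endomorphism $f$ is conjugate to a map defined over $K$ and satisfies $\deg\PC(f)\leq B$. Every holomorphic family of PCF maps which contains $f$ consists of conjugates of $f$.
\end{corollary}

\begin{proof}
Only the last assertion needs proof. By Lemma~\ref{lem:special}, the special classes form a countable union of constructible sets. We claim that the closure of each of them avoids $[f]$. In the case of a web or of a pluricanonical form of bounded degree, the defining sections lie in a projective space, so they have a nonzero limit. Invariance up to a factor passes to the limit. So do the factorization into decomposable forms and, for each factor, integrability. This proves the claim. Hence a very general member of the family is not special. By the Main Theorem, the family has finite image in $\cM$, and its base is connected.
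\end{proof}

Together with the theorem of Le \cite{Le26}, the Main Theorem also shows that the nonzero multipliers of period $n$ of non-special PCF maps have modulus at least some $c(N,d,n)>1$.

\begin{proposition}\label{prop:general}
The special classes are not Zariski dense in $\cM$. Hence the PCF classes are not Zariski dense either.
\end{proposition}

\begin{proof}
Let $f$ have algebraically independent coefficients. By \cite[Theorem~1.2]{Fak14}, it has no preperiodic subvariety of dimension strictly between $0$ and $N$. The maps of Lemma~\ref{lem:special}(2) satisfy one of finitely many critical relations, none of which holds for $f$. So it suffices to show that $f$ preserves no web.

On the preimage of a general line, $f$ is given by a general pencil, hence is simply ramified. So the preimage of every prime divisor has a non-critical component. As there is no periodic divisor, a nonempty set of prime divisors which is stable under taking non-critical components of preimages is infinite.

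Suppose that $f$ preserves a web. The divisors around which its branches have nontrivial monodromy form a finite set with this stability property, so there are none. The web is thus a union of foliations $\omega_i\in H^0(X,\Omega^r_X(e_i))$, with $e_i>0$, which $f$ permutes. If $e_i$ is maximal, then $f^*\omega_i$ vanishes along a critical component, so $\omega_i$ restricts to zero on its image. The divisors on which some $\omega_i$ restricts to zero therefore form a nonempty stable set, which is infinite. By the Jouanolou theorem for Pfaff systems \cite{CMS15}, some $\omega_i$ has a nonconstant rational first integral. The field of its first integrals defines a fibration preserved by an iterate of $f$. The fibre through a periodic point in general position has a periodic component, a contradiction.
\end{proof}

\begin{corollary}\label{cor:plane}
Up to conjugacy and with finitely many exceptions, a PCF endomorphism $f$ of $\PP^2$ of degree $d$ has one of the following properties.
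\begin{enumerate}
\item An iterate of $f$ preserves a one-parameter algebraic family of curves.
\item An iterate of $f$ is a generically finite quotient of a Latt\`es-like map in the sense of \cite{FP11}, that is, of a map induced by an affine map of $\CC^2$.
\item The map $f$ preserves a pluricanonical form up to a constant, and $\deg\PC(f)\leq6$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $f$ preserves a web, an iterate lifts to an irreducible component of the surface of its tangent directions, where it preserves the tautological foliation. If this foliation has a rational first integral, we get (1). Otherwise \cite[Theorem~A]{FP11} gives (2).
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}\label{ex:infinite}
Let $h$ be a PCF rational map of degree $d$. Its symmetric product on $(\PP^1)^N/\mathfrak S_N\simeq\PP^N$ is PCF, and it preserves the web with $N$ branches whose leaves are the hyperplanes of divisors through a given point. It has one post-critical hyperplane for each post-critical point of $h$ \cite[Section~2]{IRS}. This gives infinitely many special PCF classes, for all $N$ and $d$.
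\end{example}

\begin{example}\label{ex:FS}
The map $f=[(x_0-2x_1)^2:(x_0-2x_2)^2:x_0^2]$ of Forn\ae ss and Sibony is not special. Its post-critical set consists of the six lines $\{x_i=0\}$ and $\{x_i=x_j\}$, and the last three form a non-critical cycle. The line $\{x_0=x_1+x_2\}$ is neither critical nor post-critical, and it is mapped onto $\{x_0=x_1\}$. This is incompatible with \eqref{eq:weights}, so no pluricanonical form is preserved.

Suppose that $f$ preserves a web. The curves around which it has nontrivial monodromy form a finite set, which is stable under non-critical preimages and under the deck involutions $x_i\mapsto x_0-x_i$, $i=1,2$. The first property excludes the curves outside $\PC(f)$, and then the three lines of the cycle. The second excludes $\{x_1=0\}$ and $\{x_2=0\}$. The complement of $\{x_0=0\}$ is simply connected, so an iterate of $f$ preserves a foliation. By \cite[Theorem~C]{FP11}, some iterate has a totally invariant point. But the totally ramified points of $f$ are the first three terms of the orbit
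\[
[2:1:1]\mapsto[0:0:1]\mapsto[0:1:0]\mapsto[1:0:0]\mapsto[1:1:1]\mapsto[1:1:1],
\]
and none of them is periodic.
\end{example}

\section{Questions}\label{sec:questions}

\begin{question}
Is there an effective bound for the integer $B$ of Corollary~\ref{cor:uniform}? Can the non-special PCF classes be listed for $N=d=2$?
\end{question}

\begin{question}
Let $Z\subset\cM$ have positive dimension and contain a Zariski dense set of PCF classes. Does an iterate of its general member lift to a finite cover on which it preserves a nontrivial rational fibration?
\end{question}

\appendix
\section{Transverse Misiurewicz parameters}\label{app:transverse}

We prove Proposition~\ref{prop:transverse}. As in \cite{Duj13,BBD18}, we intersect the iterates of $\cY$ with the holomorphic motion of a hyperbolic Cantor set. To obtain transversality, we choose a Cantor set which is robustly non-pluripolar.

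\subsection{A non-pluripolar Cantor set}

Given balls $U'\Subset U$ and a psh function $u$ bounded above on $U$, we set $I(u):=\sup_Uu-\sup_{U'}u$.

\begin{lemma}\label{lem:thick}
Let $f$ be an endomorphism. There are balls $U'\Subset U$, with $\overline U\cap\cP(f)=\emptyset$ and $\overline{U'}\subset U^+$, and inverse branches $h_1,\dots,h_D$ of an iterate, defined near $\overline U$ and mapping $\overline U$ into $U'$, with the following property. For all holomorphic maps $\tilde h_i$ uniformly close enough to $h_i$ on $U$, and every psh function $u$ bounded above on $U$,
\[
\frac1D\sum_iI(u\circ\tilde h_i)\leq\frac12I(u)\qquad\text{and}\qquad\frac1D\sum_i\Bigl(\sup_Uu-\sup_Uu\circ\tilde h_i\Bigr)\leq CI(u).
\]
\end{lemma}

\begin{proof}
Take a box $U\times A$ of positive measure with $\overline U\cap\cP(f)=\emptyset$. By Lemma~\ref{lem:plus}, there are balls $U''\Subset U'\Subset U^+$ with $\mu(U'')>0$. For $p$ large, \eqref{eq:many} gives $D\geq cd^{Np}$ branches $h_i$ of $f^{-p}$ whose images meet $U''$. These images lie in $U'$, and their diameters are less than any given $r>0$.

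By homogeneity, we may assume that $\sup_Uu=0$ and $\sup_{U'}u=-1$. Such functions lie in a set $\mathcal K$ of psh functions which is compact in $L^1_{\mathrm{loc}}(U)$. Let $u_r(x)$ be the supremum of $u$ on the ball of radius $r$ about $x$, and let $\kappa\geq0$ be a test function on $U$ equal to $1$ on $U'$. The integral $\int\kappa u\,d\mu$ is continuous on $\mathcal K$ because $T$ has continuous potentials, and so is $\int\kappa u_r\,d\mu$ by Hartogs' lemma. By Dini's theorem, $\int_{U'}(u_r-u)\,d\mu\to0$ as $r\to0$, uniformly on $\mathcal K$.

If $\tilde h_i$ is close to $h_i$, then $h_i(U'')\subset\tilde h_i(U')$. For $x\in h_i(U'')$, it follows that
\[
I(u\circ\tilde h_i)\leq u_r(x)-u(x)\qquad\text{and}\qquad\sup_Uu\circ\tilde h_i\geq u(x).
\]
The sets $h_i(U'')$ are disjoint, and each has measure $d^{-Np}\mu(U'')$. Integrating over them, we bound the two averages by $C\int_{U'}(u_r-u)\,d\mu$ and $C\int_{U'}|u|\,d\mu$, with $C$ independent of $r$ and $p$. We choose first $r$, then $p$.
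\end{proof}

We apply the lemma at a point of $\Supp(\Theta_\cY\wedge R)$, and replace $S$ by a small ball about this point. The continuations $h_{i,s}$ are then as close to $h_i$ as required, and every composition of them defines a repeller. Each word $a\in\{1,\dots,D\}^{\mathbb N}$ defines a holomorphic map
\[
\ell_a(s):=\lim_nh_{a_1,s}\circ\dots\circ h_{a_n,s}\colon S\to U',
\]
which depends continuously on $a$. We call its graph a \emph{leaf}, and we write $\EE$ for the mean over $a$ with respect to the uniform Bernoulli measure.

Let $\sigma\colon U\to S$ be constant, or holomorphic with values in the subdisc of radius $1/2$ of an embedded unit disc $\DD\subset S$. By the Schwarz lemma, the graph $\{s=\sigma(y)\}$ meets the leaf of $a$ in exactly one point $(\sigma(y_a),y_a)$.

\begin{lemma}\label{lem:mean}
For every psh function $u$ bounded above on $U$, we have $\EE\bigl(\sup_Uu-u(y_a)\bigr)\leq CI(u)$. For every $\varepsilon>0$ there is $r>0$, independent of $u$ and $\sigma$, such that the balls of radius $r$ about the $y_a$ lie in $U'$ and $\EE\bigl(u_r(y_a)-u(y_a)\bigr)\leq\varepsilon I(u)$.
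\end{lemma}

\begin{proof}
The equation $s=\sigma(h_{i,s}(y))$ defines a graph $s=\sigma_i(y)$ of the same kind, and $\tilde h_i(y):=h_{i,\sigma_i(y)}(y)$ is close to $h_i$. Repeating the construction gives maps $\tilde h_{a_1\dots a_n}$ close to $h_{a_n}$, and the open sets
\[
U_n(a):=\tilde h_{a_1}\circ\tilde h_{a_1a_2}\circ\dots\circ\tilde h_{a_1\dots a_n}(U)
\]
shrink to $y_a$. Thus $\sup_{U_n(a)}u$ decreases to $u(y_a)$. Lemma~\ref{lem:thick} and summation give
\[
\EE\Bigl(\sup_{U_n(a)}u-u(y_a)\Bigr)\leq2^{1-n}CI(u).
\]
The first assertion is the case $n=0$. For fixed $n\geq1$, the set $U_n(a)\subset U'$ contains a ball of uniform radius about $y_a$, which gives the second.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:transverse}}

\begin{proof}
\emph{Step 1: a leaf which meets an iterate.} Let $\tilde G$ be a potential of $\hT$ on $S\times U$, and set $v_n:=\Lambda^n\phi_\cY+\delta d^{-n}\tilde G$. Then $dd^cv_n=d^{-Nn}f^n_*[\cY]$. By \eqref{eq:transfer} and Lemma~\ref{lem:mean} for constant $\sigma$,
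\[
\EE\,\bigl|v_n(s,\ell_a(s))-L_\cY(s)\bigr|\leq Cd^{-n}\qquad\text{for all }s\in S.
\]
Choose a test function $\kappa$ with $\int L_\cY\,dd^c\kappa\wedge R\neq0$. By Fubini's theorem, there are $n\geq1$ and $a$ such that $\int v_n(s,\ell_a(s))\,dd^c\kappa\wedge R$ is finite and nonzero. We fix this $n$. Let $Q$ be a reduced equation of $f^n(\cY)$ in $S\times U$, and let $D_a$ be the divisor of $s\mapsto Q(s,\ell_a(s))$, whenever this function is not identically zero. We have shown that some $D_a$ has a component $H$ with $R\wedge[H]\neq0$.

Among all such pairs $(a,H)$, choose one for which the multiplicity $\nu$ of $H$ in $D_a$ is minimal. The measure $R\wedge[H]$ charges no proper analytic subset of $H$. So there is a coordinate polydisc $\Delta'\times\DD$, centred at a point of its support, near the closure of which $D_a=\nu\{s_m=0\}$. For $b$ close to $a$, the divisor $D_b$ is a branched cover of $\Delta'$ of degree $\nu$ in this polydisc, and $R\wedge[D_b]\neq0$ there. By minimality, $D_b$ is $\nu$ times a graph over $\Delta'$.

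\emph{Step 2: $\nu=1$.} For $j$ large, the function $Q(s,h_{a_1,s}\circ\dots\circ h_{a_j,s}(y))$ is reduced, and it has $\nu$ zeros in $s_m\in\DD$ for each $(s',y)\in\Delta'\times U$. Suppose that $\nu\geq2$. Fix $s'$ such that, for each large $j$, these zeros are distinct for general $y$. Let $\sigma_j(y)$ be their mean, and $\rho_j(y)$ their largest distance to the mean. Then $\sigma_j$ is holomorphic, $\log\rho_j$ is psh, and $\sigma_j$ and $\rho_j$ tend to $0$ uniformly on $U$. By Step~1, every leaf meets this zero set in $\DD\times U$ at a single point, with multiplicity $\nu$.

Apply Lemma~\ref{lem:mean} to $\sigma_j$ and $u=\log\rho_j\leq0$, with $\varepsilon=1/(2\nu)$. Since $I(u)\leq-\sup_{U'}u$, we find a radius $r$, independent of $j$, and a word $b$ such that
\begin{equation}\label{eq:lower}
\rho_j(y_b)\geq\vartheta^{1+1/(2\nu)},\qquad\text{where }\vartheta:=\sup_{|y-y_b|<r}\rho_j(y).
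\end{equation}
In the coordinate $t:=s_m-\sigma_j(y)$, the zero set has the equation
\[
W(t,y):=t^\nu+\sum_{i=2}^\nu c_i(y)\,t^{\nu-i}=0,\qquad|c_i|\leq C\vartheta^i\ \text{ on }\{|y-y_b|<r\}.
\]
Near $t=0$, the leaf of $b$ is a graph $y=y(t)$ with $|y(t)-y_b|\leq C|t|$. For $j$ large, $W(t,y(t))$ has a zero $t_0$ of order $\nu$ with $|t_0|\leq\vartheta$. By the Cauchy estimates, $|W(t,y(t))-W(t,y_b)|\leq C\vartheta^{\nu+1}$ for $|t|\leq2\vartheta$. Hence
\[
|\partial_t^iW(t_0,y_b)|\leq C\vartheta^{\nu+1-i}\qquad(0\leq i<\nu).
\]
All the roots of $W(\cdot,y_b)$ therefore lie within $C\vartheta^{1+1/\nu}$ of $t_0$, and $\rho_j(y_b)\leq C\vartheta^{1+1/\nu}$. As $\vartheta\to0$ when $j\to\infty$, this contradicts \eqref{eq:lower}.

\emph{Step 3: conclusion.} Thus, for $b$ close to $a$, the leaf of $b$ meets $f^n(\cY)$ transversely over the polydisc, at smooth points, along a divisor $D_b$ with $R\wedge[D_b]\neq0$. Choose $b$ eventually periodic, and $s_0$ in the support of this measure. An iterate of $f$, which is locally biholomorphic along the leaf, maps it onto the graph of the fixed point of a repeller. This proves (1).

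For (2), enlarge $\cB$ so that $f^n$ has the required normal form at every point of $\cY\setminus\cB$. Fix a large $j$. As $\nu=1$, the zero set of Step~2 is the graph of $\sigma_j$, and $f^n(\cB)$ corresponds to a proper analytic subset of this graph. It is contained in the zero set of a bounded holomorphic function $\psi\not\equiv0$ on $U$. By Lemma~\ref{lem:mean} for $u=\log|\psi|$, some leaf meets the graph outside this set. The condition is open, so it holds for an eventually periodic word, and we conclude as before.
\end{proof}

\end{document}
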